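\documentclass[preprint]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}
\newcommand{\G}{\mathbb G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\jump}[1]{[\![#1]\!]}

\begin{document}
\begin{frontmatter}
\title{Control at a distance of the shape of deformable bodies immersed in a viscous incompressible fluid}
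\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finitely many deformable bodies in a Navier--Stokes fluid filling a bounded container in dimension two or three, with no slip at the wall or at the interfaces. The bodies are either incompressible viscoelastic solids with an arbitrary nonlinear elastic law, or viscous drops with surface tension. We prove that a smooth force, acting in an arbitrarily small part of the fluid and never on the bodies, can make them follow any prescribed smooth volume-preserving motion, with an arbitrarily small error in $C^1$. The final velocity of the whole system can be prescribed approximately at the same time. Neither the control time nor the size of the data or of the deformation is restricted. The proof has two parts. We first show that every volume-preserving motion of a body is a limit of motions driven only through its surface. We then carry the driving force to the control zone, one ball at a time, by means of rotating multipoles of high order. This second step never excites a boundary layer at the interface.
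\end{abstract}

\begin{keyword}
Fluid-structure interaction; two-phase flow; viscoelasticity; Navier--Stokes equations; no-slip condition; motion planning; global controllability.
\end{keyword}
\end{frontmatter}

\tableofcontents

\section{Introduction}

We begin with the equations and the class of solutions, and then come to the controllability theorem.

\subsection{The mathematical model}

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a smooth bounded domain. Let $\cS_0$ be an open set with smooth boundary $\Gamma_0$, such that $\overline{\cS_0}\subset\Omega$ and $\cF_0=\Omega\setminus\overline{\cS_0}$ is connected. The components of $\cS_0$ are the bodies, and $\cF_0$ is filled with fluid. We write $u$ and $\pi$ for the velocity and the pressure in all of $\Omega$. The material point $y\in\overline{\cS_0}$ is located at time $t$ at $X(t,y)$, where
\begin{equation}\label{flow}
\partial_tX(t,y)=u(t,X(t,y)),\qquad X(0,y)=y .
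\end{equation}
We set $\cS(t)=X(t,\cS_0)$, $\Gamma(t)=\partial\cS(t)$ and $\cF(t)=\Omega\setminus\overline{\cS(t)}$.

The density $\rho$ and the viscosity $\mu$ equal $1$ in the fluid and take arbitrary constant values $\rho_s,\mu_s>0$ in the bodies. With $(\nabla u)_{ij}=\partial_ju_i$ and $2D(u)=\nabla u+\nabla u^T$, the Cauchy stress is
\[
\mathsf T=2\mu D(u)-\pi\,\Id+\mathbf 1_{\cS(t)}\,\Sigma(\cdot,\nabla X)\circ X^{-1},
\]
where $\Sigma(y,F)$ is the elastic stress. Given a force $\xi$, the equations are
\begin{equation}\label{sys}
\begin{aligned}
&\rho(\partial_tu+u\cdot\nabla u)-\div\mathsf T=\xi,\qquad \div u=0 &&\text{in }\Omega\setminus\Gamma(t),\\
&\jump{u}=0,\qquad \jump{\mathsf T}n+\sigma Hn=0&&\text{on }\Gamma(t),\\
&u=0\ \text{ on }\partial\Omega,\qquad u(0,\cdot)=u_0 .
\end{aligned}
\end{equation}
Here $n$ is the unit normal pointing into the fluid, $\jump{\cdot}$ is the fluid value minus the body value, and $H=-\div_\Gamma n$. We treat two cases.
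\begin{itemize}
\item[(S)] \emph{Viscoelastic solids.} Here $\sigma=0$, and $\Sigma$ is any smooth matrix function of $y\in\overline{\cS_0}$ and of $F$ with $\det F>0$. This is the incompressible Kelvin--Voigt model at finite strain. The neo-Hookean law is $\Sigma=c\,FF^T$.
\item[(D)] \emph{Drops.} Here $\sigma>0$ and $\Sigma=0$. These are the two-phase Navier--Stokes equations with surface tension.
\end{itemize}
We call $u_0$ \emph{admissible} if it is continuous on $\overline\Omega$, smooth on $\overline{\cS_0}$ and on $\overline{\cF_0}$, divergence-free and zero on $\partial\Omega$, and if the tangential part of the stress condition in \eqref{sys} holds at $t=0$.

\subsection{Definition of strong solutions}

Fix $p\in(d+2,\infty)$. For an open set $O$, put
\[
\W(O)=W^{1,p}(0,T;L^p(O))\cap L^p(0,T;W^{2,p}(O)),\qquad \mathbb X=W^{1,p}(0,T;W^{2,p}(\Omega)).
\]
If $O$ is smooth and bounded, then $\W(O)\subset C([0,T];C^1(\overline O))$. Compositions and inverses are always taken at fixed time.

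\begin{definition}\label{strong}
A strong solution is a triple $(u,\pi,X)$ which satisfies \eqref{flow}, satisfies \eqref{sys} almost everywhere, and admits a chart. By a chart we mean a family $\Xi\in\mathbb X$ of $C^1$ diffeomorphisms of $\overline\Omega$ such that $\cS(t)=\Xi(t,\cS_0)$ and
\[
u\circ\Xi\in\W(\Omega\setminus\Gamma_0),\qquad \pi\circ\Xi\in L^p(0,T;W^{1,p}(\Omega\setminus\Gamma_0)).
\]
In case (D) we also require $\Gamma(t)$ to be of class $C^2$ for almost every $t$. The solution is piecewise smooth if $X$ is smooth and $(u,\pi)$ is smooth up to the boundary in each phase.
\end{definition}

\subsection{Main result}

An \emph{admissible motion} is a smooth map $Y:[0,T]\times\overline{\cS_0}\to\Omega$ such that $Y(0,\cdot)=\Id$, each $Y(t,\cdot)$ is injective, and $\det\nabla Y=1$. These conditions only express incompressibility and the absence of contact. We show that there is no other obstruction to approximate motion planning.

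\begin{theorem}\label{main}
Assume (S) or (D). Let $T>0$, let $u_0$ be admissible, let $Y$ be an admissible motion, and let $u_1\in W^{1,p}_0(\Omega;\R^d)$ be divergence-free. Let $\Omega_c\subset\Omega$ be an open set such that $\Omega_c\not\subset Y(t,\overline{\cS_0})$ for each $t\in[0,T]$.

Then for every $\eps>0$ there exist $\xi\in C_c^\infty((0,T)\times\Omega_c;\R^d)$ and a strong solution of \eqref{flow}, \eqref{sys} on $[0,T]$ such that
\begin{equation}\label{czone}
\supp\xi(t,\cdot)\cap\overline{\cS(t)}=\emptyset\quad\text{for all }t\in[0,T],
\end{equation}
and
\begin{equation}\label{goal}
\sup_{t\in[0,T]}\|X(t)-Y(t)\|_{C^1(\overline{\cS_0})}+\|u(T)-u_1\|_{W^{1,p}(\Omega)}\le\eps .
\end{equation}
\end{theorem}

Thus the position and the strain of every material point of every body are controlled at all times, from a small ball which may be far from the bodies. In particular, a drop can be given approximately any shape of the same volume which is isotopic to its own, as fast as one wishes. The existence of the solution up to time $T$ is part of the conclusion.

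One cannot ask for $X=Y$, since no force acts in the bodies and a general $Y$ does not satisfy their momentum equation. For the same reason \eqref{goal} makes no claim about velocities at intermediate times. Theorem \ref{shadow} below does track the velocities of the bodies when the target is compatible with their dynamics.

\medskip\noindent{\bf References.}
Our starting point is the work of Kolumb\'an \cite{Ko}, who steered one rigid body in the plane exactly, in small time, under Navier slip conditions. That paper raises the questions of dimension three, several bodies, a bounded container, arbitrary time, motion planning and the no-slip condition. Motion planning for rigid bodies was later obtained in a perfect fluid \cite{GKS} and at low Reynolds number \cite{Ko2}. Local results with the no-slip condition are in \cite{IT,BG}. Theorem \ref{main} takes up all these questions together, in their approximate form, for bodies with infinitely many degrees of freedom.

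For deformable structures and interfaces, the results we know of are linear or local. See \cite{LZ,OP} for linear hydro-elastic models, \cite{Ray,BT} for a structure located on the wall, and \cite{Co1,Co2} for two fluids with surface tension. We know of no earlier global controllability theorem for (S) or (D). When $\rho_s=\mu_s=1$, $\Sigma=0$ and $\sigma=0$, the bodies are passive patches of fluid, and the question is that of Lagrangian controllability \cite{GH,LSZ}.

For the fluid alone, global controllability was proved under Navier conditions in \cite{CMS}. Lions' problem with the no-slip condition was solved very recently by Huang, Liu and Zhuo \cite{HLZ} and by Liao, L\"u, Wang and Zhang \cite{LLWZ}. Both proofs construct oscillating boundary layers along a fixed smooth wall. A free interface adds a difficulty: an oscillation of amplitude $\lambda^{1/2}$ formally exerts a mean pressure of order $\lambda$ on a density jump, and the interface yields to it. We keep the largest oscillations away from the interface altogether.

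Several ingredients are borrowed. Carrying particles through the control zone with a potential flow is the idea of Coron's return method \cite{Cor}. Generating Lie brackets by fast oscillations is classical \cite{KJ}. The resulting Stokes drift of harmonic gradients is the basis of \cite{HLZ}, where harmonic functions that are small on the wall also appear, in a duality argument. We further use Calder\'on's harmonic exponentials \cite{Cal} and the impulse variables of \cite{Os}, and we enlarge the set of available forces step by step in the spirit of \cite{AS}. What is specific to the present proof is the explicit integrable drift of Lemma \ref{stir}, the compactly supported modification which it allows (Proposition \ref{move}), and the flexibility result for viscoelastic motions (Proposition \ref{flex}).

\medskip\noindent{\bf Generalizations and open problems.}
We use $\mu_s>0$ in Sections \ref{sbody} and \ref{slip}. The case of an undamped elastic solid is therefore left open. So are compressible bodies, rough initial data, and exact steering of the final state. Our controls are very large, and we make no claim about their optimal size.

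\paragraph{Plan of the paper}
Section \ref{prel} reduces Theorem \ref{main} to three statements. Section \ref{sbody} constructs the motion of the bodies. Section \ref{smove} shows how to displace a force inside the fluid. Section \ref{slip} proves that solutions depend in a Lipschitz way on the force. Section \ref{conc} contains closing remarks, and the explicit vector fields are built in Appendix \ref{app}.

\section{Preliminary reductions}\label{prel}

Here we separate what has to be done inside the bodies from what has to be done in the fluid.

\subsection{A reduction of Theorem \ref{main} to the case of a force acting on the whole fluid}

\begin{theorem}\label{whole}
Let $T,u_0,Y,u_1,\eps$ be as in Theorem \ref{main}. There is a piecewise smooth solution which satisfies \eqref{goal} and whose force vanishes in $\cS(t)$ for all $t$.
\end{theorem}

\begin{theorem}\label{shadow}
Let $(\hat u,\hat\pi,\hat X)$ be a piecewise smooth solution whose force $\hat f$ vanishes in the bodies. Let $\Omega_c\subset\Omega$ be an open set which meets its fluid domain at each $t\in[0,T]$. For every $\eps>0$ there exist $\xi\in C_c^\infty((0,T)\times\Omega_c)$ and a strong solution with the same initial data such that \eqref{czone} holds and
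\begin{equation}\label{shad}
\|X-\hat X\|_{C^1([0,T];C^1(\overline{\cS_0}))}+\|u(T)-\hat u(T)\|_{W^{1,p}(\Omega)}\le\eps .
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorems \ref{whole} and \ref{shadow}]
By compactness of $[0,T]$, there is $r>0$ such that at each time $\Omega_c$ contains a point at distance at least $r$ from $Y(t,\overline{\cS_0})$. Apply Theorem \ref{whole} with accuracy $\min(\eps,r)/2$, and then Theorem \ref{shadow} with accuracy $\eps/2$.
\end{proof}

Theorem \ref{whole} is proved in Section \ref{sbody}.

\subsection{Proving Theorem \ref{shadow} by displacing the force}\label{chain}

Fix $(\hat u,\hat\pi,\hat X)$. By the isotopy extension theorem, $\hat X$ extends to a smooth chart $\hat\Xi$ which is the identity at $t=0$ and near $\partial\Omega$. For $y\in\Gamma_0$, let $\hat n(t,y)$ be the normal to $\hat X(t,\Gamma_0)$ at $\hat X(t,y)$. We use the following spaces on $(0,T)\times\Gamma_0$:
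\begin{gather*}
\G_j=W^{\frac j2-\frac1{2p},p}_tL^p_y\cap L^p_tW_y^{j-\frac1p,p}\quad(j=1,2),\\
\mathbb H=W_t^{2-\frac1{2p},p}L^p_y\cap W_t^{1,p}W_y^{2-\frac1p,p}\cap L_t^pW_y^{3-\frac1p,p}.
\end{gather*}
A \emph{charted solution} $U$ is a strong solution with initial velocity $\hat u(0)$ and force in $L^p$, together with a chart $\Xi$ such that $\jump{\pi\circ\Xi}\in\G_1$ and:
\begin{itemize}
\item in case (S), $\Xi=X$ on $\cS_0$, and then we set $h=0$;
\item in case (D), $\Xi=\hat X+h\hat n$ on $\Gamma_0$, with $h\in\mathbb H$.
\end{itemize}
The given solution and $\hat\Xi$ form a charted solution $\hat U$. Writing $v=u\circ\Xi$, we define
\[
\dist(U,U')=\|\Xi-\Xi'\|_{\mathbb X}+\|h-h'\|_{\mathbb H}+\|v-v'\|_{\W(\cS_0)}+\|v(T)-v'(T)\|_{W^{1,p}(\Omega)} .
\]
It is important that this pseudo-distance ignores the velocity inside the fluid before time $T$. We call $\{(t,x):0<t<T,\ x\in\cF(t)\}$ the \emph{fluid region} of $U$.

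\begin{proposition}\label{lip}
There is $\delta_0>0$ with the following property. Let $U^*$ be a charted solution with force $f^*$ and $\dist(U^*,\hat U)<\delta_0$, and let $\cK$ be a compact subset of its fluid region. For $k$ near $0$ in $L^p((0,T)\times\Omega)$ there is a charted solution $U(k)$, with $U(0)=U^*$, whose force $f$ satisfies $f\circ\Xi=f^*\circ\Xi^*+k$. Moreover $\Xi=\Xi^*$ on $(\Xi^*)^{-1}(\cK)$, and the map
\[
k\mapsto(\Xi,v,h)\in\mathbb X\times\W(\Omega\setminus\Gamma_0)\times\mathbb H
\]
is Lipschitz.
\end{proposition}

The second statement involves neither bodies nor boundaries. Let $B_r=B(0,r)$, let $\mathbf e$ be the first basis vector, and set
\[
\cN(u)=\partial_tu+u\cdot\nabla u-\Delta u .
\]
In this statement $\W$ stands for $\W(B_3)$ on a bounded open time interval $I$.

\begin{proposition}\label{move}
There is $\delta=\delta(d,p)\in(0,1/10)$ such that the following holds for all $I$, all $f\in C_c^\infty(I\times B(\mathbf e,\delta))$ and all $R,\eta>0$. With each $u\in\W$ such that $\|u\|_\W\le R$ one can associate $w\in\W$, $q\in L^p(I;W^{1,p}(B_3))$ and $g,e\in L^p(I\times B_3)$, all compactly supported in $I\times B_3$, such that
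\begin{equation}\label{moveeq}
\div w=0,\qquad \cN(u+w)-\cN(u)+\nabla q=g-f+e,
\end{equation}
and $g$ is compactly supported in $I\times B(-\mathbf e,2)$. The map $u\mapsto e=e[u]\in L^p$ is bounded by $\eta$ and is $\eta$-Lipschitz.
\end{proposition}

These propositions are proved in Sections \ref{slip} and \ref{smove} respectively.

\begin{proof}[Proof of Theorem \ref{shadow} from Propositions \ref{lip} and \ref{move}]
It suffices to find charted solutions $U$, with forces $\xi$ of the required kind, for which $\dist(U,\hat U)$ is arbitrarily small. Indeed, extend the restriction of $\hat u$ to the bodies to a smooth field on $[0,T]\times\R^d$. As $\dist(U,\hat U)\to0$, the difference between $u$ and this field tends to zero in $C^1(\overline{\cS(t)})$, uniformly in $t$. Gronwall's lemma then takes care of the first term in \eqref{shad}. For the second, $v(T)\to\hat v(T)$ in $W^{1,p}$ and $\Xi(T)\to\hat\Xi(T)$ in $C^1$, so $u(T)\to\hat u(T)$ in $W^{1,p}$.

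\emph{Step 1: an elementary move.} Let $U^*,f^*,\cK$ be as in Proposition \ref{lip}, with $\supp f^*\subset\cK$. Suppose that $\overline I\times\overline B(x_0,2r)\subset\cK$ and $|x_1-x_0|=r$. Let $f_1\in L^p$ be compactly supported in $I\times B(x_1,\delta r/2)$. We claim that there is a charted solution, arbitrarily close to $U^*$ for $\dist$, whose fluid region contains $\cK$ and whose force is exactly $f^*-f_1+g$, with $g$ compactly supported in $I\times B(x_0,r)$.

After a rigid motion and a parabolic rescaling we may assume $r=2$, $x_0=-\mathbf e$ and $x_1=\mathbf e$. Then $I\times B_3\subset\cK$. For $e\in L^p(I\times B_3)$ with $\|e\|_{L^p}\le\eta_0$, Proposition \ref{lip} with $k=-e\circ\Xi^*$ gives a solution. Its chart does not vary over $\cK$. Hence its force is $f^*-e$, and its velocity $u^e$, restricted to $I\times B_3$, is a Lipschitz function of $e$ with values in $\W$. Let $L$ be the Lipschitz constant and $R$ a bound for $\|u^e\|_\W$.

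Take $\eta\le\eta_0/2$ with $\eta L\le1/2$, and $f\in C_c^\infty(I\times B(\mathbf e,\delta))$ with $\|f-f_1\|_{L^p}\le\eta$. By Proposition \ref{move}, the map
\[
e\longmapsto e[u^e]+f_1-f
\]
is a contraction of the closed ball of radius $2\eta$. At its fixed point, add $w$ to the velocity and $q$ to the pressure. Since $w$ and $q$ are compactly supported in the fluid region, we get a charted solution at distance zero from the previous one, hence at distance $O(\eta)$ from $U^*$. By \eqref{moveeq}, its force is
\[
(f^*-e)+g-f+e[u^e]=f^*-f_1+g .
\]

\emph{Step 2: chains of balls.} Apply Proposition \ref{lip} at $\hat U$ to replace $\hat f\circ\hat\Xi$ by a nearby element of $C_c^\infty((0,T)\times\cF_0)$. We obtain $U^*$, as close to $\hat U$ as we wish, whose force $f^*$ is compactly supported in its fluid region. Its fluid domains $\cF^*(t)$ are connected and meet $\Omega_c$.

Let $(t,x)\in\supp f^*$ and join $x$ to $\Omega_c$ by a path in $\cF^*(t)$. We find an interval $I\ni t$, a radius $r$ and points $x=z_0,\dots,z_J$ such that
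\begin{itemize}
\item $|z_{j+1}-z_j|\le\delta r/4$ and $B(z_J,r)\subset\Omega_c$;
\item the cylinders $\overline I\times\overline B(z_j,2r)$ lie in the fluid region.
\end{itemize}
Finitely many of the sets $I\times B(z_0,r)$ cover $\supp f^*$. Split $f^*$ accordingly, and let $\cK$ be the union of all the corresponding cylinders.

The ball $\overline B(z_j,r)$ is covered by $B(z_{j+1},r)$ and by a fixed number of balls of radius $\delta r/2$ centered on $\partial B(z_{j+1},r)$. So a partition of unity and a fixed number of elementary moves replace a piece of the force supported in $I\times B(z_j,r)$ by one supported in $I\times B(z_{j+1},r)$. The other pieces are unchanged. The total number of moves is known in advance, so the sum of the distances travelled can be made arbitrarily small. In particular we stay within $\delta_0$ of $\hat U$.

At the end the force is compactly supported in the union of the sets $I\times B(z_J,r)$. One more application of Proposition \ref{lip} replaces it by a smooth force with compact support in that union.
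\end{proof}

\paragraph{Notation}
For vector fields $a,m$ and a diffeomorphism $\Phi$, we set
\[
\cR(m)=\nabla m-\nabla m^T,\qquad L_am=a\cdot\nabla m+\nabla a^Tm,\qquad \Phi^*m=\nabla\Phi^T(m\circ\Phi),\qquad\Phi_*=(\Phi^{-1})^* .
\]
We shall use the identities
\begin{equation}\label{lamb}
m\cdot\nabla m=\cR(m)m+\tfrac12\nabla|m|^2,\qquad L_am=\cR(m)a+\nabla(a\cdot m),\qquad (\partial_t+L_a)\Phi_*m=\Phi_*\partial_tm ,
\end{equation}
where in the last one $\Phi$ is the flow of $a$. The operator $\Phi^*\Delta\Phi_*$ has the scalar principal part $G^{ij}\partial_i\partial_j$, with $G=\nabla\Phi^{-1}\nabla\Phi^{-T}$; here $\nabla\Phi^{-1}$ denotes the inverse matrix of $\nabla\Phi$. Finally, $[a,b]=a\cdot\nabla b-b\cdot\nabla a$.

\section{The motion of the bodies}\label{sbody}

This section proves Theorem \ref{whole}. We first solve the momentum equation in the bodies with no boundary condition. We then fit a fluid flow around them.

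\subsection{Approximating a motion by unforced motions}

We start with an extension procedure. Let $z$ be smooth and divergence-free on $\overline{\cS_0}$. Extend it linearly to a field in $C_c^\infty(\Omega)$. The divergence of the extension has mean zero in the connected set $\cF_0$ and vanishes to infinite order on $\partial\cF_0$. It can therefore be removed with the Bogovskii operator of $\cF_0$, which is a right inverse of the divergence from the mean-zero functions of $H^j_0$ to $H_0^{j+1}$, for every $j$ \cite{GHH}. We get a smooth divergence-free extension supported in $\overline\Omega$.

The same can be done, smoothly in $t$, on $Y(t,\overline{\cS_0})$. One extends $Y$ to an isotopy $\Theta$ of $\overline\Omega$ and conjugates by the Piola transform $z\mapsto(\nabla\Theta\,z/\det\nabla\Theta)\circ\Theta^{-1}$, which preserves divergence-free fields.

Let $\cB\supset\overline\Omega$ be a ball centered at $0$, and regard $\overline\cB$ as a subset of a much larger flat torus $\mathbb T$. Let $v_0$ be the extension of $u_0|_{\cS_0}$, and $u_Y$ that of $\partial_tY\circ Y^{-1}$. The flow of $u_Y$ extends $Y$ to $\mathbb T$, and we still call it $Y$. By density we may assume $u_1\in C_c^\infty(\Omega)$. We also extend $\Sigma$ to a smooth function on $\mathbb T\times\R^{d\times d}$, keeping its values for $y\in\overline{\cS_0}$ and $F$ near the range of $\nabla Y$. Set $\nu=\mu_s/\rho_s$ and $\Sigma_X=\rho_s^{-1}\Sigma(\cdot,\nabla X)\circ X^{-1}$.

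\begin{proposition}\label{flex}
For every $\eta>0$ there is a smooth divergence-free field $u$ on $[0,T]\times\mathbb T$, with flow $X$ and $u(0)=v_0$, such that
\begin{equation}\label{bulk}
\partial_tu+u\cdot\nabla u-\nu\Delta u-\div\Sigma_X\quad\text{is a gradient in }\cB,
\end{equation}
and $\sup_t\|X(t)-Y(t)\|_{C^2}+\|u(T)-u_1\|_{C^2}\le\eta$.
\end{proposition}

Let $\mathbb P$ be the Leray projection on $\mathbb T$. Given smooth fields $a,g$ with $\div a=0$, consider
\begin{equation}\label{aux}
\begin{gathered}
\partial_tm+L_um-\nu\Delta m=\div\Sigma_X+g,\qquad u=a+\mathbb Pm,\qquad\partial_tX=u\circ X,\\
m(0)=v_0,\qquad X(0)=\Id .
\end{gathered}
\end{equation}
If $g=0$ and $\cR(a)=0$ in $\cB$, then $u-m$ is a gradient in $\cB$, and \eqref{bulk} follows from \eqref{lamb}. The next lemma says that \eqref{aux} depends on $a$ only through its flow.

\begin{lemma}\label{cont}
Fix $g$, and suppose that \eqref{aux} with $a=a^0$ has a smooth solution $(m^0,X^0)$ on $[0,T]$. Let $a^i$ be smooth divergence-free fields whose flows $\Phi^i$ converge to the flow $\Phi^0$ of $a^0$ in $C([0,T];C^{10}(\mathbb T))$. Then for large $i$, system \eqref{aux} with $a=a^i$ has a smooth solution on $[0,T]$, and $(m^i,X^i)\to(m^0,X^0)$ in $C([0,T];H^4\times C^2)$.
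\end{lemma}

\begin{proof}
Let $\Phi$ be the flow of $a$. By \eqref{lamb}, in the unknowns $\tilde m=\Phi^*m$ and $\ell=X^{-1}\circ\Phi$ the system becomes
\begin{equation}\label{aux2}
\begin{gathered}
\partial_t\tilde m+L_V\tilde m-\nu\Phi^*\Delta\Phi_*\tilde m=\Phi^*(\div\Sigma_X+g),\qquad\partial_t\ell+V\cdot\nabla\ell=0,\\
V=(\nabla\Phi)^{-1}\,(\mathbb P\Phi_*\tilde m)\circ\Phi .
\end{gathered}
\end{equation}
No time derivative of $\Phi$ appears. We have $\div V=0$. Since $\det\nabla X=1$, the matrix $\nabla X\circ X^{-1}$ is the transposed cofactor matrix of $\nabla(\ell\circ\Phi^{-1})$. So $\Sigma_X$ is a smooth function of $\ell\circ\Phi^{-1}$ and of its gradient.

Thus \eqref{aux2} is a uniformly parabolic equation coupled to a transport equation. By the usual energy method it has a local smooth solution, which continues as long as $(\tilde m,\ell-\Id)$ is bounded in $H^4\times H^5$. Let $\eta_i$ be the distance between $\Phi^i$ and $\Phi^0$, and set
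\[
M=\tilde m^i-\tilde m^0,\qquad N=\ell^i-\ell^0,\qquad y=\|M\|_{H^4}^2+\|N\|_{H^5}^2 .
\]
As long as $y\le1$, the following estimates hold with constants independent of $i$.

Since $\tilde m^0$ is smooth, $\|V^i-V^0\|_{H^j}\le C(\|M\|_{H^j}+\eta_i)$ for $j\le5$. Since $H^3$ is an algebra, $\partial_tM-\nu(\Phi^i)^*\Delta\Phi^i_*M$ has $H^3$ norm at most $C(y^{1/2}+\eta_i)$. G\aa rding's inequality gives
\[
\tfrac{d}{dt}\|M\|_{H^4}^2+c\|M\|_{H^5}^2\le C(y+\eta_i^2).
\]
Next, $\partial_tN+V^i\cdot\nabla N=-(V^i-V^0)\cdot\nabla\ell^0$, and the commutator estimate gives
\[
\tfrac d{dt}\|N\|_{H^5}^2\le C\|V^i\|_{H^5}\|N\|_{H^5}^2+C\|V^i-V^0\|_{H^5}\|N\|_{H^5}\le c\|M\|_{H^5}^2+C(y+\eta_i^2).
\]
Adding these, we find $y\le C\eta_i^2$. For large $i$ the solution therefore reaches time $T$, and the convergence follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flex}]
\emph{Step 1: no constraint on $a$.} Let $m^0$ solve the linear problem
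\[
\partial_tm^0+L_{u_Y}m^0-\nu\Delta m^0=\div\Sigma_Y+g,\qquad m^0(0)=v_0 .
\]
We can choose $g\in C_c^\infty((0,T)\times(\mathbb T\setminus\overline\cB))$ so that $m^0(T)$ is as close as we wish to $u_1$ in $H^4$. Otherwise, by the Hahn--Banach theorem, the adjoint equation would have a solution $z$ with nonzero final value in $H^{-4}$ which vanishes on $(0,T)\times(\mathbb T\setminus\overline\cB)$. For $t<T$ this solution is smooth and satisfies $|\partial_tz+\nu\Delta z|\le C(|z|+|\nabla z|)$. A solution of this inequality which vanishes on an open cylinder vanishes at the same times on the whole connected domain. This is the unique continuation theorem of \cite{SS}, whose Carleman estimate is applied to each component. Hence $z=0$, a contradiction.

Set $a^0=u_Y-\mathbb Pm^0$. Then $(m^0,Y)$ solves \eqref{aux} with $a=a^0$.

\emph{Step 2: replacing $a^0$ by fields which are irrotational in $\cB$.} Approximate $a^0$ in $L^1(0,T;C^{11})$ by a finite sum $c=\sum_j\alpha_j(t)c_j(x)$. Here $\alpha_j\in C_c^\infty(0,T)$, and each $c_j$ is either constant or a shear $\zeta\cos(k\cdot x+\vartheta)$ with $\zeta\perp k$. The flow of $c$ approximates that of $a^0$ in $C([0,T];C^{10})$.

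Up to a similarity and a constant factor, a shear equals $\cos(2x_2)\,\mathbf e$. A direct computation gives
\[
\cos(2x_2)\,\mathbf e=\tfrac12\big[\nabla(e^{x_1}\cos x_2),\nabla(e^{-x_1}\cos x_2)\big].
\]
These two gradients are planar and divergence-free. Cutting off their stream functions outside $\overline\cB$, we get divergence-free fields $b_j,b_j'$ on $\mathbb T$ which are irrotational in $\cB$ and satisfy $c_j=\frac12[b_j,b_j']$ there. Take $\alpha\in C_c^\infty(0,T)$ equal to $1$ on the supports of the $\alpha_j$. Then
\[
c=b_0+\sum_{\text{shears}}\tfrac12[\alpha_jb_j,\alpha b_j'],
\]
where $b_0$ is divergence-free, independent of $x$ in $\cB$, and zero near $t=0$ and $t=T$.

By Lemma \ref{avg} we can replace the brackets, one after the other, by fields
\[
\lambda_j^{1/2}\big(\cos(\lambda_jt)\,\alpha_jb_j+\sin(\lambda_jt)\,\alpha b_j'\big),
\]
with an arbitrarily small change of the flow each time. The final field $a$ is irrotational in $\cB$ and vanishes near $t=0$ and $t=T$. Apply Lemma \ref{cont}. The resulting solution satisfies \eqref{bulk} and $u(0)=v_0$. Moreover $X$ is close to $Y$, and $u(T)=\mathbb Pm(T)$ is close to $u_1$ in $H^4\subset C^2$.
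\end{proof}

\subsection{Proof of Theorem \ref{whole}}

Take $u,X$ from Proposition \ref{flex}, with $\eta$ small. On $\cS(t)=X(t,\cS_0)$ we keep this velocity and the pressure provided by \eqref{bulk}. It remains to define the fluid flow.

For $z$ divergence-free in $\cB$, the skew matrix
\[
A[z]_{ij}(x)=\int_0^1s^{d-2}\big(z_i(sx)x_j-z_j(sx)x_i\big)\,ds
\]
satisfies $\div A[z]=z$, where $(\div A)_i=\partial_jA_{ij}$. Fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $Y([0,T]\times\overline{\cS_0})$, and set
\[
\tilde u=u_1+\div\big(\chi A[u-u_1]\big).
\]
This field is divergence-free, equals $u$ on the bodies and vanishes on $\partial\Omega$. It satisfies $\|\tilde u(T)-u_1\|_{C^1}\le C\eta$.

The field $u_0-\tilde u(0)$ is smooth and divergence-free on $\overline{\cF_0}$ and vanishes on $\partial\cF_0$. Transport it to $\cF(t)$ by the Piola transform of an isotopy extending $X|_{\cS_0}$, multiply by $1-t/T$, and add the result to $\tilde u$. Now $\tilde u(0)=u_0$, while $\tilde u(T)$ and the boundary values are unchanged.

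Let $-\mathfrak t$ be the tangential part of $\jump{\mathsf T}n$ for this velocity. It vanishes at $t=0$ because $u_0$ is admissible. Let $\varrho$ be the distance to $\Gamma(t)$ in the fluid, and extend $\mathfrak t$ and $n$ to be constant along normal lines. With a cutoff $\chi_0$ equal to $1$ near $0$, and $r>0$ small, add in the fluid the field
\[
z_r=\div\Big(\tfrac12\varrho^2\chi_0(\varrho/r)\,(\mathfrak t\otimes n-n\otimes\mathfrak t)\Big).
\]
It is divergence-free and vanishes at $t=0$. Near $\Gamma(t)$ it equals $\varrho\,\mathfrak t+O(\varrho^2)$, so $z_r=0$ and $2D(z_r)n=\mathfrak t$ on $\Gamma(t)$. The tangential stress condition is thus restored. As $r\to0$, $z_r$ is bounded in $W^{1,\infty}$ and supported in a layer of width $O(r)$. Hence $z_r(T)\to0$ in $W^{1,p}$.

Finally, choose a smooth fluid pressure with the boundary value required by the normal stress condition, including the term $\sigma H$. Define the force in the fluid to be the left-hand side of the momentum equation. For $\eta$ and then $r$ small, \eqref{goal} holds. \qed

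\section{Displacing a force inside the fluid}\label{smove}

We now prove Proposition \ref{move}. During short pulses, an almost potential flow takes the particles of $B(\mathbf e,\delta)$ to a neighborhood of $-\mathbf e$ and brings them back. While they are there, they receive in advance the momentum which $f$ would have given them.

\subsection{Two families of vector fields}

The following lemmas are proved in Appendix \ref{app}. In both, the error is smaller than any prescribed negative power of the cost, provided the geometry is thin enough. From now on $\eps$ denotes a width.

\begin{lemma}\label{stir}
There is a nonnegative $\beta\in C_c^\infty((0,1)\times B(-\mathbf e,1/2))$ with the following property. For all $\eps\in(0,1/10)$ and $K\ge1$ there is $\delta\in(0,\eps/2)$ such that, for all large $\Lambda$, there is a divergence-free $a\in C_c^\infty((0,1)\times B_{1+\eps})$ whose flow $\Phi^a$ satisfies:
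\begin{itemize}
\item[(i)] $\Phi^a_1=\Id$ and $\|a\|_{C^2_{s,x}}+\sup_s\|(\Phi^a_s)^{\pm1}-\Id\|_{C^4}\le\Lambda$;
\item[(ii)] $a=\nabla\phi+a'+a''$, where $\phi,a''\in C_c^\infty((0,1)\times B_{1+\eps})$, $a'\in C_c^\infty((0,1)\times B_1)$ and $\|a''\|_{C^2_{s,x}}\le\Lambda^{-K}$;
\item[(iii)] $\gamma(x):=\int_0^1\beta(s,\Phi^a_s(x))\,ds\ge1/100$ for $x\in B(\mathbf e,\delta)$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{proj}
For every $K\ge1$ there is $\eps\in(0,1/10)$ such that, for all large $\Lambda$, there are linear operators $P,Q',Q''$ on the fields $m\in L^p(\R^d)$ supported in $\overline B_{1+\eps}$ with the following properties. The field
\[
Qm=m+\nabla Pm+Q'm+Q''m
\]
is divergence-free. Both $Pm$ and $Q''m$ are supported in $\overline B_2$, and $Q'm$ is supported in $\overline B_{1-\eps/2}$. Finally, for $j=0,1,2$,
\[
\|Pm\|_{W^{j+1,p}}\le\Lambda\|m\|_{W^{j,p}},\qquad\|Q'm\|_{C^2}\le\Lambda\|m\|_{W^{-1,p}},\qquad\|Q''m\|_{C^2}\le\Lambda^{-K}\|m\|_{W^{-1,p}} .
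\]
\end{lemma}

\subsection{Construction of the modified flow}

Let $\alpha\ge1$ be a number to be fixed, and set
\[
\theta=\Lambda^{-\alpha},\qquad\tau=\theta^{2p},\qquad K=(4p+1)\alpha .
\]
Take $\eps$ from Lemma \ref{proj}. Then take $\delta$ and $a$ from Lemma \ref{stir}, applied with $\eps/2$ in place of $\eps$.

In this section \emph{the exponents $C$ depend only on $d$ and $p$}. In particular they do not depend on $\alpha$. Estimates hold for $\Lambda$ above a threshold which may depend on $\alpha,I,f,R$, so that multiplicative constants are absorbed in $\Lambda^C$. We take $\alpha$ larger than the finitely many exponents $C$ that occur. This fixes $\delta=\delta(d,p)$.

Assume $\|u\|_\W\le2R$. Cover the time support of $f$ by consecutive intervals of length $\theta$, contained in a compact subset of $I$. Outside these intervals all our fields are zero. We describe the construction on one of them, translated to $[0,\theta]$, and we call $[0,\tau]$ its \emph{pulse}.

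Let $a_\tau(t)=\tau^{-1}a(t/\tau)$, and define $\phi_\tau,a_\tau',a_\tau'',\beta_\tau$ in the same way. The flow $\Phi$ of $a_\tau$ is the identity for $t\ge\tau$, and also outside $B_{1+\eps/2}$. Put $F=\gamma^{-1}\int_0^\theta f\,dt$ and
\[
m_0(t,x)=F(x)\int_0^t\beta_\tau(s,\Phi_s(x))\,ds-\int_0^tf(s,x)\,ds,\qquad g_0=\beta_\tau\,\Phi_*F .
\]
By Lemma \ref{stir},
\begin{equation}\label{m0}
m_0(0)=m_0(\theta)=0,\qquad\sup_t\|m_0(t)\|_{C^2}\le\Lambda^C\theta,\qquad\Phi_*\partial_tm_0=g_0-\Phi_*f .
\end{equation}
Moreover $m_0$ is supported in $B(\mathbf e,\delta)$, and $g_0$ in $B(-\mathbf e,1/2)$.

We would like to replace $u$ by the transported field $\Phi_*(u+m_0)$. This creates the defect
\[
S=(\Phi_*-1)(\partial_tu-f)-\Delta(\Phi_*u-u).
\]
It is supported in $[0,\tau]\times\overline B_{1+\eps/2}$, and $\|S\|_{L^p}\le\Lambda^C$. It need not be small in $L^p$, so we absorb it with a corrector. Let $r\in\W(\R^d)$, on the time interval $(0,\theta)$, solve the linear parabolic system
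\[
\partial_tr-\Phi^*\Delta\Phi_*r=-\Phi^*S,\qquad r(0)=0 .
\]

\begin{lemma}\label{corr}
We have $\sup_{[0,\theta]}\|r(t)\|_{W^{1,p}}\le\Lambda^C\theta^2$.
\end{lemma}

\begin{proof}
The matrix $G$ of the principal part satisfies $G\ge\Lambda^{-C}\Id$ and $\|G\|_{C^1_x}\le\Lambda^C$. The lower-order coefficients are bounded by $\Lambda^C$. Let $y=\|r\|_{W^{1,p}}$. Each component $z$ of $r$ or of $\nabla r$ satisfies
\[
\partial_tz-\div(G\nabla z)=k_0+\div k_1,\qquad\|k_0\|_{L^p_x}+\|k_1\|_{L^p_x}\le\Lambda^C(y+\|S\|_{L^p_x}).
\]
Multiply by $|z|^{p-2}z$ and use the dissipation to absorb $\nabla z$. This gives
\[
\tfrac d{dt}\|z\|_{L^p_x}^p\le\Lambda^C\big(\|k_0\|_{L^p_x}\,y^{p-1}+\|k_1\|^2_{L^p_x}\,y^{p-2}\big).
\]
Summing over the components, we get $\frac d{dt}y^2\le\Lambda^C(y^2+\|S\|_{L^p_x}^2)$. Since $\Lambda^C\theta\le1$, Gronwall's and H\"older's inequalities yield
\[
y^2\le\Lambda^C\int_0^\tau\|S\|_{L^p_x}^2\,dt\le\Lambda^C\tau^{1-2/p}=\Lambda^C\theta^{2p-4}.
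\]
It remains to recall that $p>4$.
\end{proof}

Choose $\chi\in C_c^\infty(B_{1+\eps})$ equal to $1$ near $\overline B_{1+\eps/2}$. Choose a smooth $\zeta(t)$ equal to $1$ on $[0,\theta/2]$ and to $0$ near $\theta$, with $0\le\zeta\le1$ and $|\zeta'|\le4/\theta$. Define
\[
m=\Phi_*(u+m_0+\zeta\chi r)-u,\qquad w=a_\tau+Qm .
\]
The field $m$ is supported in $\overline B_{1+\eps}$ and vanishes at $t=0$ and $t=\theta$. The pieces therefore glue to fields $m,w\in\W$. Clearly $w$ is divergence-free and compactly supported in $I\times B_3$.

\subsection{Estimating the remainder}

We have $\zeta\chi=1$ on the support of $S$, and $\Phi=\Id$ near the supports of $\zeta'$ and $\nabla\chi$. Thus \eqref{lamb}, \eqref{m0} and the equation for $r$ give
\begin{equation}\label{meq}
\partial_tm-\Delta m+L_{a_\tau}(u+m)=g_0-f+e_1,
\end{equation}
where
\[
e_1=-\Delta\Phi_*m_0+\zeta'\chi r-\zeta\,(2\nabla\chi\cdot\nabla r+r\Delta\chi).
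\]
By \eqref{m0}, Lemma \ref{corr} and the embedding $\W\subset C_tC^1_x$,
\begin{equation}\label{mest}
\|e_1\|_{L^p}\le\Lambda^C\theta,\qquad\|m(t)\|_{W^{1,p}}\le\Lambda^C\big(\theta+\mathbf 1_{\rm pulses}(t)\big).
\end{equation}
Equation \eqref{meq} then implies $\|\partial_tm\|_{L^p_tW_x^{-1,p}}\le\Lambda^C\tau^{-1}$.

Now write
\[
w=m+\nabla(\phi_\tau+Pm)+w'+w'',\qquad w'=a_\tau'+Q'm,\qquad w''=a''_\tau+Q''m .
\]
Then $\cR(u+w)=\cR(u+m)+\cR(w')+\cR(w'')$. Since $w=a_\tau+Qm$, we also have
\[
\cR(u+m)(u+w)-\cR(u)u=\cR(u+m)a_\tau+\cR(u+m)Qm+\cR(m)u .
\]
Using \eqref{lamb} and \eqref{meq}, we obtain \eqref{moveeq} with $e=e_1+e_2+e_3$ and
\begin{align*}
q&=a_\tau\cdot(u+m)-u\cdot w-\tfrac12|w|^2-(\partial_t-\Delta)(\phi_\tau+Pm),\\
g&=g_0+(\partial_t-\Delta)w'+\cR(w')(u+w),\\
e_2&=\cR(u+m)Qm+\cR(m)u,\\
e_3&=(\partial_t-\Delta)w''+\cR(w'')(u+w).
\end{align*}
These fields have the required regularity and supports, because $B_1\cup B(-\mathbf e,1/2)\subset B(-\mathbf e,2)$.

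By Lemma \ref{proj} and $p>d$, we have $\|Qm\|_{L^\infty_x}\le\Lambda^C\|m\|_{W_x^{1,p}}$. The pulses have total length at most $|I|\tau/\theta$. So \eqref{mest} gives
\[
\|e_2\|_{L^p}\le\Lambda^C\big(\theta+(\tau/\theta)^{1/p}\big)\le\Lambda^C\theta .
\]
Next, $\|u+w\|_{L^\infty}\le\Lambda^C\tau^{-1}$. The bounds on $a''$, $Q''$ and $\partial_tm$ give
\[
\|e_3\|_{L^p}\le\Lambda^{C-K}\tau^{-2}=\Lambda^C\theta .
\]
Altogether $\|e[u]\|_{L^p}\le\Lambda^{C-\alpha}$ whenever $\|u\|_\W\le2R$, and this tends to $0$ as $\Lambda\to\infty$.

Finally, $m$ and $w$ are continuous affine functions of $u$. So $e[\cdot]$ is a continuous polynomial of degree at most two, and its differential is
\[
De[u]k=\tfrac12\big(e[u+k]-e[u-k]\big).
\]
Taking $\|k\|_\W=R$, we see that $\|De[u]\|\le\Lambda^{C-\alpha}/R$ for $\|u\|_\W\le R$. Proposition \ref{move} follows by taking $\Lambda$ large. \qed

\section{Dependence of the solution on the force}\label{slip}

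We deduce Proposition \ref{lip} from maximal regularity and the inverse function theorem. The point to watch is that $\delta_0$ must depend neither on $\cK$ nor on the velocity of $U^*$ inside the fluid.

\subsection{The linear problem}

Let $\dot W^{-1,p}$ be the dual of $W^{1,p'}(\Omega)/\R$, and set
\[
\mathbb D=L^p_tW^{1,p}(\Omega\setminus\Gamma_0)\cap W_t^{1,p}\dot W^{-1,p}.
\]
Let $\mathbb E$ be the space of triples $(v,\varpi,h)$ such that
\begin{itemize}
\item $v\in\W(\Omega\setminus\Gamma_0)$, with $\jump v=0$ and $v|_{\partial\Omega}=0$;
\item $\varpi\in L^p_t(W^{1,p}(\Omega\setminus\Gamma_0)/\R)$, with $\jump\varpi\in\G_1$;
\item $h\in\mathbb H$.
\end{itemize}
Let $\mathbb F=L^p\times\mathbb D\times\G_1\times\G_2$. We denote by $\mathbb E_0$ and $\mathbb F_0$ the subspaces on which all the existing traces at the initial time vanish. In case (S), the unknown $h$ and the factor $\G_2$ are omitted.

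We use the following known result. For a smooth closed interface in a smooth bounded domain, and on any finite time interval, the two-phase Stokes operator
\begin{equation}\label{stokes}
(v,\varpi,h)\mapsto\Big(\rho\partial_tv-\mu\Delta v+\nabla\varpi,\ \div v,\ \jump{2\mu D(v)-\varpi\Id}n+\sigma(\Delta_\Gamma h)n,\ \partial_th-v\cdot n\Big)
\end{equation}
is an isomorphism from $\mathbb E_0$ onto $\mathbb F_0$. For $\sigma>0$ this is \cite[Theorem 3.1]{KPW}. For the problem without $h$, see \cite[Chapter 8]{PS}, and also \cite{MS} and \cite[Theorem B.3]{AM}.

\subsection{The equations in a chart}

Choose $\kappa\in C_c^\infty(\Omega)$ equal to $1$ near $\overline{\cS_0}$ and to $0$ on the spatial projection of $(\Xi^*)^{-1}(\cK)$, which is a compact subset of $\cF_0$. We look for $(v,\varpi,h)$ in $(v^*,\pi^*\circ\Xi^*,h^*)+\mathbb E_0$, and we define the chart by
\[
\Xi=\Xi^*+\kappa E\int_0^t(v-v^*)|_{\cS_0}\,ds\quad\text{in case (S)},\qquad \Xi=\Xi^*+\kappa E\big((h-h^*)\hat n\big)\quad\text{in case (D)}.
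\]
Here $E$ is a linear extension operator, bounded into $W^{j,p}(\Omega)$ for $j=1,2$. It is defined on $W^{j,p}(\cS_0)$ in case (S) and on $W^{j-1/p,p}(\Gamma_0)$ in case (D).

Let $\nabla_\Xi=(\nabla\Xi)^{-T}\nabla$, and mark in the same way the other objects read in the chart. The system asks that
\begin{equation}\label{chart}
\begin{gathered}
\rho\big(\partial_tv+(v-\partial_t\Xi)\cdot\nabla_\Xi v\big)-\mu\Delta_\Xi v+\nabla_\Xi\varpi-\mathbf 1_{\cS_0}\div_\Xi\Sigma(\cdot,\nabla\Xi),\\
\div\big((\operatorname{cof}\nabla\Xi)^Tv\big),\qquad\jump{\mathsf T_\Xi}n_\Xi+\sigma H_\Xi n_\Xi,\qquad\partial_th-(v-\hat v-h\,\partial_t\hat n)\cdot\frac{n_\Xi}{\hat n\cdot n_\Xi}
\end{gathered}
\end{equation}
be equal to $(f^*\circ\Xi^*+k,0,0,0)$. The last equation is present only in case (D). It says that $\Xi(t,\Gamma_0)$ moves with the flow of $u$.

The spaces $W^{1,p}_tW^{1,p}_x$, $\G_1$ and $\G_2$ are algebras of continuous functions, because $p>d+2$. Also $h\in\mathbb H$ implies $\partial_th,\nabla h\in\G_2$ and $\nabla^2h\in\G_1$. The second entry of \eqref{chart} equals $\operatorname{cof}\nabla\Xi:\nabla v$, and its two expressions provide the two halves of the norm of $\mathbb D$. Hence \eqref{chart}, minus its value at $U^*$, defines a $C^1$ map from a neighborhood of $0$ in $\mathbb E_0$ to $\mathbb F_0$. It suffices to prove that its differential $\mathcal L$ at $0$ is invertible.

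\subsection{Inverting the differential}

For $J=(t_0,t_0+s)\subset(0,T)$, let $\mathbb E_0(J)$ and $\mathbb F_0(J)$ be the corresponding spaces on $J$, normed through extension by zero to $(-\infty,t_0+s)$. Embedding constants are then independent of $s$.

Let $\mathcal L_{t_0}$ be the operator \eqref{stokes} for the fixed interface $\hat X(t_0,\Gamma_0)$, read in the fixed chart $\hat\Xi(t_0)$ as in \eqref{chart}. It depends continuously on $t_0$ in operator norm. So its inverse on $\mathbb F_0(J)$ is bounded independently of $J$. We claim that
\begin{equation}\label{pert}
\|\mathcal L-\mathcal L_{t_0}\|_{\mathbb E_0(J)\to\mathbb F_0(J)}\le C\delta_0+o(1)\qquad\text{as }s\to0,
\end{equation}
uniformly in $t_0$. Here $C$ depends only on $\hat U$, while $o(1)$ may depend on $U^*$ and $\kappa$. Let $(\dot v,\dot\varpi,\dot h)$ be an increment of norm one, and $\dot\Xi$ the corresponding increment of the chart. There are four kinds of terms.

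\emph{(a) Changes in the coefficients of $\dot v$ and $\dot\varpi$ in the first three entries.} These coefficients are smooth functions of $\nabla\Xi^*$. Their differences $c$ from the frozen coefficients satisfy
\[
\|c\|_{C(\overline J;W^{1,p})}+\|\partial_tc\|_{L^p(J;W^{1,p})}\le C\delta_0+o(1).
\]
This quantity controls the norm of multiplication by $c$ on $L^p_tL^p_x$ and $L^p_tW_x^{1,p}$. It does so also on the functions of $W_t^{1,p}L^p_x$ and of $\G_1$ which vanish at $t_0$.

\emph{(b) Convective terms containing $\dot v$.} Since $\dot v$ is bounded in $L^\infty_tW_x^{1,\infty}$, these are at most
\[
C\|v^*\|_{L^p(J;W^{1,p})}+C\|\partial_t\Xi^*\|_{L^p(J;L^p)}=o(1).
\]

\emph{(c) Terms containing $\dot\Xi$, other than through $H_\Xi$.} They include all the elastic terms. In both cases $\partial_t\dot\Xi$ is bounded in $L^p_tW^{2,p}_x\cap L^\infty_tW^{1,p}_x$, and $\dot\Xi(t_0)=0$. Therefore
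\[
\|\dot\Xi\|_{C(\overline J;W^{2,p})}+\|\partial_t\dot\Xi\|_{L^p(J;W^{1,p})}+\|\nabla\dot\Xi|_{\Gamma_0}\|_{\G_1}=o(1).
\]
In the first three entries of \eqref{chart}, these terms are bounded by this quantity times fixed norms of $U^*$.

\emph{(d) The curvature and the kinematic condition, in case (D).} The curvature is a quasilinear operator of second order in $h$, with coefficients that are smooth in $(t,y,h,\nabla h)$. Its principal part at $h=0$ is that of the Laplace--Beltrami operator of $\hat X(t,\Gamma_0)$. Since $\|h^*\|_{\mathbb H}<\delta_0$, the change in the principal part contributes $C\delta_0+o(1)$. The other terms contain only $\dot h$ and $\nabla\dot h$, which are $o(1)$ in $\G_1$.

In the last entry of \eqref{chart}, the term $\dot h\,\partial_t\hat n$ is $o(1)$ in $\G_2$. The variation of the normal is multiplied by $v^*-\hat v-h^*\partial_t\hat n$. This factor is $O(\delta_0)$ in $\G_2$, by the trace theorem \emph{from the side of the bodies}. Finally, the coefficient of $\dot v$ differs from $-\hat n(t_0)$ by a multiplier of $\G_2$ of norm $C\delta_0+o(1)$.

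This proves \eqref{pert}. Fix $\delta_0$ small in terms of $\hat U$. Then $\mathcal L$ is invertible on every sufficiently short interval $J$. It is also causal. To solve $\mathcal L\dot U=F$ on $(0,T)$, solve on a first interval, extend that solution to an element of $\mathbb E_0$, and subtract its image from $F$. The new right-hand side vanishes on the first interval, and we repeat. Finitely many steps give existence, and uniqueness follows in the same way. The inverse function theorem now proves Proposition \ref{lip}. \qed

\section{Conclusion}\label{conc}

Theorem \ref{whole} and Propositions \ref{lip} and \ref{move} are now established, up to the explicit constructions of the appendix. Theorem \ref{main} follows by Section \ref{prel}.

The control works on two separate families of time scales. The slower oscillations, from Section \ref{sbody}, pass through the bodies, and their drift produces the prescribed deformation. The much faster pulses of Section \ref{smove} are chosen afterwards. The bodies feel them only through the small error $e$.

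The argument of Section \ref{chain} knows the bodies and the wall only through Proposition \ref{lip}. It therefore applies to any other structure or boundary condition for which that Lipschitz dependence can be checked. When there is no body, it gives a proof of global approximate controllability for smooth data with no-slip walls, a result of \cite{HLZ,LLWZ}, in which no boundary layer is constructed.

\appendix
\renewcommand*{\thesection}{\Alph{section}}
\section{Design of the controls}\label{app}

\subsection{An averaging lemma}

We need the classical bracket approximation with constants that are polynomial in the data.

\begin{lemma}\label{avg}
For each $j\ge1$ there is $C=C(j,d,T)$ with the following property. Let $b_0,b_1,b_2$ be smooth time-dependent fields on $[0,T]$, periodic or compactly supported in space. Let $\Psi$ be the flow of $c=b_0+\frac12[b_1,b_2]$, and let $\Phi^\lambda$ be the flow of
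\[
a^\lambda=b_0+\lambda^{1/2}\big(\cos(\lambda t)\,b_1+\sin(\lambda t)\,b_2\big).
\]
If $M\ge2$ bounds the $C^{j+5}_{t,x}$ norms of $b_0,b_1,b_2$ and of $\Psi^{\pm1}-\Id$, then for $\lambda\ge M^{2C}$,
\[
\sup_t\|(\Phi^\lambda_t)^{\pm1}-\Psi_t^{\pm1}\|_{C^j}\le M^C\lambda^{-1/2}.
\]
\end{lemma}

\begin{proof}
With a fast variable $s$, put $a_1=\cos s\,b_1+\sin s\,b_2$ and $z_1=\sin s\,b_1+(1-\cos s)\,b_2$. The mean in $s$ of $z_1\cdot\nabla a_1$ is $\frac12[b_1,b_2]$. Hence
\[
z_2=\int_0^s\big(z_1\cdot\nabla a_1-\tfrac12[b_1,b_2]\big)\,ds'
\]
is periodic in $s$. Let $Z=\Id+\lambda^{-1/2}z_1+\lambda^{-1}z_2$, evaluated at $s=\lambda t$. It is a diffeomorphism, $M^C\lambda^{-1/2}$-close to $\Id$ in $C^{j+2}$, and $Z_0=\Id$.

By Taylor's formula, both $\partial_tZ+c\cdot\nabla Z$ and $a^\lambda\circ Z$ are equal to
\[
b_0+\lambda^{1/2}a_1+z_1\cdot\nabla a_1+O(M^C\lambda^{-1/2})\quad\text{in }C^{j+1}.
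\]
So $\tilde\Phi=Z\circ\Psi$ satisfies $a^\lambda\circ\tilde\Phi-\partial_t\tilde\Phi=O(M^C\lambda^{-1/2})$ in $C^{j+1}$. Now $\tilde\Phi^{-1}\circ\Phi^\lambda$ is the flow of the field $(\nabla\tilde\Phi)^{-1}(a^\lambda\circ\tilde\Phi-\partial_t\tilde\Phi)$, which obeys the same bound with a larger $C$. This flow and its inverse are therefore $M^C\lambda^{-1/2}$-close to $\Id$ in $C^j$. Composing with $\tilde\Phi$ gives the result.
\end{proof}

\subsection{Proof of Lemma \ref{stir}}

Let $\psi$ be harmonic in $\R^d\setminus\{0\}$ and homogeneous of degree $-(l+d-2)$, with $l\ge1$. By Euler's identity, the skew matrix
\[
\cA[\psi]_{ij}=l^{-1}(x_i\partial_j\psi-x_j\partial_i\psi)
\]
satisfies $\div\cA[\psi]=\nabla\psi$. Thus, for any smooth $\kappa$ vanishing near $0$, the field
\begin{equation}\label{cut}
\div(\kappa\cA[\psi])=\nabla(\kappa\psi)+(\cA[\psi]-\psi\,\Id)\nabla\kappa
\end{equation}
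is divergence-free.

Let $\delta<\eps/2$, and let $k$ be a large integer. Take a radial cutoff $\kappa$, compactly supported in $\{1-2\delta<|x|<1+\eps\}$ and equal to $1$ on $\{1-\delta\le|x|\le1+\eps/2\}$. Set
\[
\psi=e^{4\delta k}\,\frac{(x_1+ix_2)^k}{|x|^{2k+d-2}},\qquad b=b_1+ib_2=\div(\kappa\cA[\psi]).
\]
Below, $C_j$ and $C'$ depend only on $d$ and on the number $j$ of derivatives, and $k$ is large in terms of $\eps$ and $\delta$. We have
\begin{equation}\label{psib}
\begin{gathered}
|\psi|\ge1\ \text{ on }B(\mathbf e,\delta),\qquad\|b\|_{C^j}\le e^{C_j\delta k},\\
\|(\cA[\psi]-\psi\,\Id)\nabla\kappa\|_{C^2(\{|x|\ge1\})}\le e^{4\delta k-\eps k/3}.
\end{gathered}
\end{equation}

\emph{The drift is a differential rotation.} Let $Jx=(-x_2,x_1)$ if $d=2$ and $Jx=(-x_2,x_1,0)$ if $d=3$. Let $c=\frac12[b_1,b_2]=\frac12\operatorname{Im}(\bar b\cdot\nabla b)$. We have
\begin{equation}\label{equi}
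b(e^{\vartheta J}x)=e^{ik\vartheta}e^{\vartheta J}b(x),
\end{equation}
so $c$ is invariant under the rotations $e^{\vartheta J}$. The reflection $x_2\mapsto-x_2$ changes $b$ into $\bar b$, hence $c$ into $-c$. On $\{x_2=0\}$, only the second component of $c$ can therefore be nonzero. It follows that $c=\omega(x)Jx$, with $\omega$ invariant under the rotations.

The function $\omega=c_2/x_1$ is smooth, and $\|\omega\|_{C^j}\le\|c\|_{C^{j+1}}$. The flow of $c$ and its inverse are
\[
\Psi_t^{\pm1}(x)=e^{\pm t\omega(x)J}x .
\]
Hence $\|\Psi^{\pm1}-\Id\|_{C^j}\le e^{C_j\delta k}$ for $t\in[0,1]$. This is the key point of the construction. For a general field of the size of $c$, Gronwall's lemma would only give a doubly exponential bound.

\emph{The rotation is fast near $\mathbf e$.} On $B(\mathbf e,\delta)$ we have $b=\nabla\psi$, so $\nabla b$ is symmetric. Differentiating \eqref{equi} gives $(\nabla b)Jx=ikb+Jb$. Consequently
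\[
2\omega|Jx|^2=\operatorname{Im}\big(\bar b\cdot(\nabla b)Jx\big)=k|b|^2+\operatorname{Im}(\bar b\cdot Jb)\ge(k-1)|b|^2 .
\]
Moreover $|Jx|\,|b|\ge|Jx\cdot\nabla\psi|=k|\psi|\ge k$. So for large $k$, every point of $B(\mathbf e,\delta)$ makes at least one full turn, at constant speed, during $t\in[0,1]$. Its angle is within $1/10$ of a half-turn, modulo full turns, for a set of times of measure at least $1/100$. At those times $|\Psi_t(x)+\mathbf e|\le\delta+1/10$.

\emph{End of the proof.} Apply Lemma \ref{avg} with $b_0=0$, $T=1$, $j=4$ and $\lambda=e^{C'\delta k}$. For $C'$ large, $(\Phi^\lambda)^{\pm1}$ is within $1/10$ of $\Psi^{\pm1}$ in $C^4$.

Fix $\varsigma\in C_c^\infty((0,1);[0,1])$, nondecreasing on $[0,1/2]$ and equal to $1$ near $1/2$. Fix a nonnegative $\beta_0\in C_c^\infty(B(-\mathbf e,1/2))$ equal to $1$ on $B(-\mathbf e,1/3)$. Set
\[
a(s,x)=\varsigma'(s)\,a^\lambda(\varsigma(s),x),\qquad\beta(s,x)=\mathbf 1_{s<1/2}\,\varsigma'(s)\beta_0(x).
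\]
Then $\Phi^a_s=\Phi^\lambda_{\varsigma(s)}$, so $\Phi^a_1=\Id$. Also $\gamma(x)=\int_0^1\beta_0(\Phi^\lambda_t(x))\,dt\ge1/100$ on $B(\mathbf e,\delta)$, which is (iii).

Formula \eqref{cut} gives the decomposition in (ii), where $a'$ comes from the inner part of $\nabla\kappa$ and $a''$ from the outer part. By \eqref{psib}, there is $C_*=C_*(d)$ such that the quantity in (i) is at most $e^{C_*\delta k}$ and $\|a''\|_{C^2}\le e^{C_*\delta k-\eps k/3}$. It remains to choose $\delta$ with $3C_*\delta(K+2)\le\eps$, and $k=\lfloor\log\Lambda/(C_*\delta)\rfloor$. \qed

\subsection{Proof of Lemma \ref{proj}}

Let $\psi$ be the Newtonian potential of $\div m$, so that $m-\nabla\psi$ is divergence-free. By the Calder\'on--Zygmund estimates, $\|\psi\|_{W^{j+1,p}(B_2)}\le C\|m\|_{W^{j,p}}$. The function $\psi$ is harmonic for $|x|>1+\eps$ and is $O(|x|^{1-d})$ at infinity. On the sphere of radius $r_0=1+2\eps$ it is bounded by $C_\eps\|m\|_{W^{-1,p}}$.

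For $|x|>r_0$, expand $\psi$ in spherical harmonics:
\[
\psi=\sum_{l\ge1}\psi_l,\qquad\psi_l(x)=\Big(\frac{r_0}{|x|}\Big)^{l+d-2}Y_l\Big(\frac x{|x|}\Big),\qquad\|Y_l\|_{C^3}\le C_\eps l^{C}\|m\|_{W^{-1,p}} .
\]
Each $\psi_l$ is defined on $\R^d\setminus\{0\}$. For an integer $N$, let $\psi'$ and $\cA'$ be the sums of $\psi_l$ and of $\cA[\psi_l]$ over $l\le N$. Let $\psi''$ and $\cA''$ be the sums over $l>N$. Since $r_0/(1-\eps)<e^{4\eps}$ and $2r_0/3<e^{-1/5}$,
\begin{align*}
\|\psi'\|_{C^3}+\|\cA'\|_{C^2}&\le C_\eps e^{4\eps N}\|m\|_{W^{-1,p}}&&\text{on }\{1-\eps\le|x|\le2\},\\
\|\psi''\|_{C^3}+\|\cA''\|_{C^2}&\le C_\eps e^{-N/5}\|m\|_{W^{-1,p}}&&\text{on }\{3/2\le|x|\le2\}.
\end{align*}
Let $\kappa'$ be smooth, equal to $0$ on $B_{1-\eps}$ and to $1$ outside $B_{1-\eps/2}$. Let $\kappa''$ be smooth, equal to $0$ on $B_{3/2}$ and to $1$ outside $B_2$. Define the divergence-free field
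\[
Qm=m-\nabla\psi+\div(\kappa'\cA'+\kappa''\cA'').
\]
By \eqref{cut}, it has the stated form with
\[
Pm=(1-\kappa'')(\kappa'\psi'-\psi),\qquad Q'm=(\cA'-\psi'\Id)\nabla\kappa',\qquad Q''m=(\cA''-\psi''\Id)\nabla\kappa'' .
\]
The supports are as required. The estimates hold for large $\Lambda$ if we choose $\eps$ with $25K\eps<1$, and $N=\lfloor\log\Lambda/(5\eps)\rfloor$. \qed

\end{document}
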